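# Beating Two on Unrelated Machines with Heavy and Light Processing Times

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm is known to improve by a constant on the factor 2 of Lenstra, Shmoys, and Tardos for minimizing makespan on unrelated machines. Such improvements exist for restricted assignment, but they need a job to have the same size on all of its machines.

We drop that requirement. For absolute constants $\epsilon,\tau>0$, we give a $(2-\epsilon)$-approximation for all instances in which every processing time is either at most $\tau\cdot OPT$ or more than $OPT/2$. Within these two ranges the times are arbitrary and unrelated. The algorithm runs in quasi-polynomial time, and in polynomial time if each job has at most two eligible machines. It combines a recursive local search with a linear program that is strengthened whenever the search fails. Processing times between the two ranges are not covered.

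## 1 Introduction

An instance of scheduling on unrelated machines consists of jobs $\mathcal J$, machines $\mathcal M$, and processing times $p_{ij}\in[0,\infty]$. The task is to assign the jobs so that the largest machine load, the makespan, is as small as possible. We write $OPT$ for the optimum and $n=|\mathcal J|+|\mathcal M|$.

Lenstra, Shmoys, and Tardos [LST90] gave a 2-approximation and showed that a ratio below $3/2$ is NP-hard. The upper bound has since moved only to $2-1/|\mathcal M|$ [SV05]; see [SST26] for a recent account.

Svensson [Sve11] broke the barrier for restricted assignment, where $p_{ij}\in\{p_j,\infty\}$, by bounding the integrality gap of the configuration LP by $33/17$. Jansen and Rohwedder [JR20] reached $11/6+\epsilon$ in quasi-polynomial time. Chakrabarty, Khanna, and Li [CKL15] beat 2 in polynomial time for one heavy and one light size. This route does not extend to unrelated sizes, since the configuration LP then has gap 2, even if every job has only two eligible machines [VW14].

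The closest work on unrelated sizes is by Bamas, Lindermayr, Megow, Rohwedder, and Schlöter [BLMRS24]. They showed that the case of two finite processing times is equivalent to the two-valued Santa Claus problem. With the algorithm of [CCK09], this gives ratio $2-1/\mathrm{polylog}(n)$ in quasi-polynomial time, and $2-n^{-\delta}$ in polynomial time for each fixed $\delta>0$. Their reduction from makespan is limited to two values, for which all light jobs are interchangeable.

We obtain a constant improvement with any number of values. Call an instance *heavy/light* if each processing time is at most $\tau\cdot OPT$ or more than $OPT/2$.

**Theorem 1.1.** *There are absolute constants $\epsilon,\tau>0$ and a randomized algorithm that, on every heavy/light instance, returns a schedule of makespan at most $(2-\epsilon)OPT$. Its expected running time is $n^{O(\log n)}$ times a polynomial in the input length.*

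**Theorem 1.2.** *If in addition every job has at most two eligible machines, the expected running time is polynomial.*

These results fall short of the general problem, because they exclude medium processing times. The constants are also very small.

Several ingredients come from earlier work:

- The local search descends from Haxell's [Hax95], as adapted in [AFS12, Sve11]. Bounding its depth by geometric growth is due to [PS16, AKS17].
- Trees linked by flow networks appear in [BCG09, CCK09], and the matroid view in [DRZ20].
- Bamas and Rohwedder [BR23] used local search to pass from one source to many.
- Our tree-building step is a recursive greedy algorithm. Rohwedder's version for uniform degrees is reported in [Bam24].
- We use the slots of [ST93] and the clusters of [BS06].

What we add is a way to combine trees of very different scales at constant loss (Section 3), and a way to move light jobs whose sizes change from machine to machine (Section 4).

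## 2 Preliminaries

We try target makespans in steps of $1+\epsilon$ and keep the best schedule found. After scaling, we may thus assume $OPT\le 1\le(1+\epsilon)OPT$, and it suffices to reach makespan $2-3\epsilon$.

Delete all pairs with $p_{ij}>1$. Each remaining pair is *light* ($p_{ij}\le\tau$) or *heavy* ($p_{ij}>1/3$). Fix an optimal schedule $\sigma^*$; it has at most one heavy job per machine. Jobs with some $p_{ij}\le\tau/n$ are placed on such a machine at the end, at a cost of $\tau$. So we assume all $p_{ij}>\tau/n$.

The incidence vector $x^*$ of $\sigma^*$ satisfies

$$\text{[LP]}\qquad \sum_i x_{ij}=1,\qquad \sum_j p_{ij}x_{ij}\le1,\qquad \sum_{j\text{ heavy on }i}x_{ij}\le 1,\qquad x\ge0.$$

We use the following form of the rounding in [LST90, ST93]. Suppose a fractional assignment has heavy mass at most 1 on each machine. Then we can find a schedule in its support with at most one heavy job per machine, in which each light load grows by at most $\tau$.

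The next lemma is a variant of the clustering in [BS06].

**Lemma 2.1.** *Let $y$ distribute each job's unit mass over slots of capacity 1 and over exits. Each exit belongs to one job and has mass at most $1/4$. We can compute a matching $M$ of some jobs to slots, in the support of $y$, and disjoint sets of exits, called demands, each of mass at least $1/8$, with the following property.*

*For any choice of a probability distribution on each demand, we can find a fractional assignment $z$ of all jobs, in the support of $y$, that*

1. *gives each exit half of its probability (zero outside the demands);*
2. *uses only slots occupied in $M$, within capacity;*
3. *has mass at least $1/2$ on each edge of $M$.*

**Proof.** Cancel cycles so that the job-slot support is a forest, and root each tree at a job. At each slot, keep the heaviest child edge and cut the others. Each cut edge has mass at most $1/2$.

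If a component contains a childless slot, all its jobs can be matched within it, and we do so. Every other component is a tree on jobs whose edges are slots. It has one job more than it has slots, and it lost mass at most $1/2$ at its root. Its exits therefore have mass at least $1/2$.

In such a tree, choose a job $j_0$ none of whose branches holds more than half of the exit mass. Count the exits of $j_0$ as separate branches. Split the branches into two demands, each with at least a quarter of the mass. Match every job other than $j_0$ to the slot on its way to $j_0$. To obtain $z$, send half a unit from $j_0$ into each demand along alternating paths. Each branch carries at most $1/2$. ∎

**Lemma 2.2.** *For every $\Delta\ge1$ there is a $K$ with the following property. Consider a loopless edge-weighted graph of weighted degree at most $\Delta$, with disjoint vertex groups of size $K$. In expected polynomial time we can choose one vertex per group so that each chosen vertex has weight at most $1/8$ to the other chosen vertices.*

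**Proof.** Choose uniformly and independently. Let $\Gamma_k(v)$ be the neighbors of $v$ whose edge weight lies in $(\Delta2^{-k-1},\Delta2^{-k}]$, so $|\Gamma_k(v)|<2^{k+1}$. Put $\delta=1/(64\Delta)$ and $t=\lceil\delta(|\Gamma_k(v)|+2^{k/2})\rceil$.

The bad event $B(v,k)$ is that $v$ and at least $t$ vertices of $\Gamma_k(v)$ are chosen. If no bad event occurs, each chosen vertex has weight at most $6\delta\Delta<1/8$ to the others.

The event has probability at most $q(B)=K^{-1}(e/\delta K)^t$ and depends on at most $2t/\delta$ groups. Set $x(B)=e^{2t/\delta}q(B)$. Each group is involved in at most $K2^{k+2}$ events with index $k$. For large $K$, the $x$-values of all events involving a group therefore sum to at most

$$\sum_{k\ge0}2^{k+2}\left(\frac{e^{1+2/\delta}}{\delta K}\right)^{\max(1,\,\delta2^{k/2})}\le\frac12 .$$

Hence $\Pr[B]\le x(B)\prod(1-x(B'))$, where the product is over events sharing a group with $B$. Under this condition the Moser–Tardos algorithm [MT10] avoids all bad events after an expected $\sum_B x(B)/(1-x(B))$ resamplings. ∎

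## 3 Overview of Techniques: Serving All Sources

A machine that receives a job of size nearly 1 must give up a little light load. The jobs it evicts may be heavy elsewhere and force further evictions. We therefore need trees of evictions, one for each part of the instance that is stuck, and they must not compete too much for machines. This section treats that problem abstractly. Throughout, $\alpha=2^{38}$.

**Definition 3.1.** A *system* is a directed graph of size $n^{O(1)}$ together with a set $S$ of *sources*, $|S|\le n^{O(1)}$.

- Some vertices without outgoing arcs are *sinks*. Each sink is either *free* or a *node*.
- Some vertices without incoming arcs are *requests*. Each request $a$ is owned by a node or a source, and has a *value* $u(a)$, a power of two in $[n^{-O(1)},1/\alpha]$.

A set $X$ of requests is *served by* a set $O$ of nodes if vertex-disjoint paths lead from $X$ to free sinks and nodes of $O$.

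The sets of requests and nodes that can be linked to sinks by disjoint paths form a matroid, a gammoid [Sch03]. Let $B_O$ be the set of nodes outside $O$. Then $X$ is served by $O$ exactly when $X\cup B_O$ is independent.

For a multiset $U$ of requests, we say that $X$ is served by $O$ *over* $U$ if $X$ is independent after contracting $U+B_O$. This is preserved by shrinking $X$ or $U$ and by enlarging $O$. We use three elementary facts.

- **(F1)** If $X_1$ is served by $O_1$ over $U$, and $X_2$ by $O_2$ over $U+X_1$, then $X_1\cup X_2$ is served by $O_1\cup O_2$ over $U$.
- **(F2)** After adding one element to $U$, or deleting one node from $O$, it suffices to drop one element of $X$.
- **(F3)** Suppose $X$ is served over $U$ by $O$ but not by $O'\subseteq O$. Then some circuit of $X+U+B_{O'}$ contains a node of $O\setminus O'$. Moving this node into $O'$ lowers the nullity of that multiset by one. Starting from $O'=\emptyset$, we see that $|X|+|U|$ nodes suffice.

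**Copies.** A *copy* of a node or source is that object together with a weight $\theta$, a power of two. We write $w(\cdot)$ for total weight.

**Definition 3.2.** A *layered solution* is a sequence $Y_0,Y_1,\dots,Y_D,Y_{D+1}=\emptyset$, where $Y_0$ consists of source copies and the other layers of node copies. All weights are at least $n^{-O(1)}$. Each copy has a set of its requests of total value in $[1,2]$. A request $a$ of a copy of weight $\theta$ has weight $\theta u(a)$. For each $d$ and each weight, the requests of $Y_d$ with that weight are served by the nodes of $Y_{d+1}$ with that weight.

So requests of different weight or depth do not compete, which makes layered solutions easy to find greedily. The following theorem removes this separation and also reaches every source.

**Theorem 3.3.** *Suppose an oracle, given any set $Z$ of source copies with weights in $[1,n^{O(1)}]$, returns a layered solution with $Y_0\subseteq Z$ and $w(Y_0)\ge w(Z)/2$. Then in polynomial time, with oracle calls, we can find nodes $O$ and requests $X$ such that*

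1. *$X$ is a union of at most $\alpha$ sets, each served by $O$;*
2. *every source and every node of $O$ owns value at least $1/\alpha$ in $X$.*

### 3.1 The local search

We first serve all source copies, keeping different weights separate. In this subsection we multiply the weights in layer $d$ by $32^d$. A request $a$ of a copy $y$ then weighs $32u(a)w(y)$, and in a layered solution $y$ owns weight between $32w(y)$ and $64w(y)$. The word "served" is applied to each weight separately.

A set of requests *supports* $y$ if it contains requests of $y$ of weight at least $2^{-12}w(y)$. A *state over* $U$ is a pair $\sigma=(X,O)$ such that $X$ is served by $O$ over $U$, and $X$ supports every copy in $O$. We write $X(\sigma)$ for its requests.

**Claim 3.4.** *If a state over $U$ supports $Z$, it can be shrunk to a state over $U$ that supports $Z$ and has $w(X)\le2^{-10}(w(Z)+w(U))$.*

**Proof.** Go through the weights in decreasing order. Each needed copy $y$ keeps requests of weight between $2^{-12}w(y)$ and $2^{-11}w(y)$. By (F3), the kept requests need nodes of total weight at most $w(X)+w(U)$. Thus $w(X)\le 2^{-11}(w(Z)+w(X)+w(U))$. ∎

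The procedure below receives a subset $Y$ of one layer of a layered solution. It also receives a state $\sigma$ over $U$ that supports a set $\Sigma$ of source copies and a set $P$ of node copies. It first supports most children of $Y$. It then rebuilds most of $\Sigma$ so as to leave room for the requests of $Y$.

**Algorithm 1: Extend$(Y,U,\sigma,\Sigma,P)$**

1. Let $A$ be the requests of $Y$. By (F3), choose a subset $Y'$ of the next layer that serves $A$ and has $w(Y')\le w(A)$. Set $R\leftarrow Y'$.
2. While $w(R)>3w(Y)$: set $\sigma\leftarrow\text{Extend}(R,U,\sigma,\Sigma,P\cup(Y'\setminus R))$, and delete from $R$ the copies now supported.
3. Set $Z\leftarrow\Sigma$ and let $\sigma'$ be empty. Shrink $\sigma$ by Claim 3.4 so that it supports $Z\cup P\cup(Y'\setminus R)$.
4. While $w(Z)>100w(Y)$:
   - call the oracle on $Z$ and let $Z_0$ be the top layer;
   - set $\sigma'\leftarrow\text{Extend}(Z_0,\,U+A+X(\sigma),\,\sigma',\,\Sigma\setminus Z,\,\emptyset)$;
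   - delete from $Z$ the copies supported by $\sigma'$, and shrink $\sigma$ again as in step 3.
5. Let $A'$ be a largest subset of $A$ served by $Y'\setminus R$ over $U+X(\sigma)$. Return the union of $\sigma$, $(A',Y'\setminus R)$, and $\sigma'$.

**Lemma 3.5.** *Suppose $w(Y)\ge 1$, $w(U)\le3w(Y)$, and $w(P)\le40w(Y)$. Then Extend returns, in polynomial time, a state over $U$ that supports $\Sigma$, $P$, and at least half of the weight of $Y$.*

**Proof.** Every recursive call has a first argument of weight at least $3w(Y)$, and the total weight of all copies is polynomial. We use downward induction on $w(Y)$.

In step 2 the preconditions hold, since $w(P)+w(Y')\le104w(Y)\le40w(R)$. In steps 3 and 4, Claim 3.4 gives
$$w(X(\sigma))\le2^{-10}\bigl(w(Z)+107w(Y)\bigr).$$
So in step 4 we have $w(U+A+X(\sigma))\le68w(Y)+2^{-10}w(Z)\le w(Z)\le 3w(Z_0)$. Also, $\sigma'$ remains a state over $U+A+X(\sigma)$, because $\sigma$ only shrinks.

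At step 5 we have $w(X(\sigma))\le w(Y)$. By (F2),
$$w(A\setminus A')\le w(U)+w(X(\sigma))+w(R)\le7w(Y).$$
An unsupported $y\in Y$ has lost more than $31w(y)$, so such copies weigh less than $w(Y)/2$ in total. By (F1), the returned union is a state over $U$.

In both loops the remaining weight decreases geometrically. So each call makes $O(1)$ direct calls with weight in any one interval $[2^k,2^{k+1})$, and all these weights exceed $2w(Y)$. There are $O(\log n)$ such intervals, so the total number of calls is $2^{O(\log n)}$. ∎

Let $J>|S|$ and $H>16|S|^2J$ be the smallest such powers of two. Repeatedly call the oracle on the unsupported source copies, and then call Extend with $U=P=\emptyset$. This gives a state over $\emptyset$ that supports every source at every weight $1,2,4,\dots,H$. Each of its copies owns value at least $2^{-17}$.

### 3.2 Merging the weights

We now let heavy requests displace light ones. A source that suffers too much moves on to its next heavier copy.

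**Lemma 3.6.** *Suppose we are given the following.*

- *There are classes $c$, each with a weight $\theta_c$ and a set $F_c$ of requests served by a set $N_c$ of nodes. These requests and nodes have weight $\theta_c$.*
- *The classes are divided into groups. Within a group, any two weights differ by a factor of at least 16.*
- *Each source has a sequence of copies, each at most twice as heavy as the previous one. The last is heavier than the total weight $W$ of all first copies.*
- *Each node of a class and each source copy $y$ owns requests of total weight at least $8w(y)$, each weighing at most $w(y)/8$.*

*Then in polynomial time we can select nodes, requests, and one copy of each source such that every selected $y$ owns selected requests of weight at least $w(y)/8$, and in each group the selected requests are served by the selected nodes.*

**Proof.** We maintain growing sets of *picked* requests, *active* owners, and *dead* owners, and shrinking sets $L_c\subseteq F_c$ of *live* requests. Let $P_c$ be the picks in class $c$, and let $P_{>c}$ be the picks in heavier classes of its group. Initially $L_c=F_c$ and the first copy of each source is active.

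We keep $L_c$ served over $P_{>c}$ by the non-dead nodes of $N_c$. By (F2), this costs at most one live request per element of $P_{>c}$ and per dead node of $N_c$. Apply the following rules until none applies.

1. An owner $y$ dies if its live requests weigh less than $4w(y)$.
2. If an active source copy is dead, the next copy becomes active.
3. An active non-dead $y$ whose live picks weigh less than $w(y)/8$ picks another live request.
4. If $P_c\cap L_c$ is not served over $P_{>c}$ by the active non-dead nodes of $N_c$, activate a node as in (F3).

Each activation in class $c$ lowers the nullity in (F3). That nullity starts at zero, and it rises by at most one per pick in $P_c+P_{>c}$ or death in $N_c$. These events therefore bound the number of activations.

At any moment, let $p$ be the weight of all picks, $\ell$ the weight of requests no longer live, and $z$ and $z'$ the weights of dead nodes and dead source copies. Put $p'=\sum_c\theta_c|P_{>c}|\le p/15$. Then
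$$4(z+z')\le\ell\le p'+z,$$
so $z+z'\le p'/3$ and $\ell\le4p'/3$. The active owners weigh at most
$$(p+p'+z)+(W+2z')\le W+10p/9.$$
Each holds live picks of at most a quarter of its weight. Thus $p\le 4p/45+W/4+5p/18$, which gives $p<W$ and $z'<W$. So no last copy dies.

At the end, select the active non-dead owners and their live picks. Apply (F1) to the classes of each group in order of decreasing weight. ∎

**Proof of Theorem 3.3.** Lemma 3.6 needs the requests of a copy to outweigh it, and the state from Section 3.1 does not provide this. So we apply the lemma twice, using a second weight.

For each copy of weight $h$ in that state, and each power of two $j\in[h/H,J]$, make a copy in class $(h,j)$. Put its request $a$ in class $(32u(a)h,\ 2^{35}u(a)j)$, which is again in the allowed range. The requests of class $(h,j)$ are a subset of the state's requests of weight $h$, so they are served.

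Give class $(h,j)$ the weight $\sqrt{hj}$. A request then weighs $2^{20}u(a)$ times its owner, so every owner has 8 times its own weight. Group the classes by $j$ and $\log_2h \bmod 8$. Treat each pair $(s,j)$ with $1\le j\le J$ as a source, with copies $h=1,2,\dots,H$. The first copies weigh at most $4|S|\sqrt J<\sqrt H$. Lemma 3.6 leaves every selected owner with value at least $2^{-23}$.

Now take these groups as classes, with weight $j$, keeping one copy of each node per class. A request weighs $2^{35}u(a)\le1/8$ times its owner, and every owner has at least $2^{12}$ times its own weight. Group the classes by $\log_2h\bmod 8$ and $\log_2j\bmod4$. Give source $s$ the copies $j=1,2,\dots,J$. Lemma 3.6 returns 32 served sets in which every selected owner has value at least $2^{-38}$. ∎

## 4 Proof of Main Result

An evicted job may be light on its new machine, with a size for which nothing has been reserved. We will add such jobs on top of the existing load. This is harmless unless the receiving machine also takes a job of size nearly 1, and three measures deal with that case:

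- Colorings stop a machine from dumping load on itself.
- Lemma 2.2 separates senders from receivers.
- Machines on which many senders depend get extra room from the linear program.

**Constants.** Put $C=2^{21}$ and $\Delta_0=4\alpha^4C$. Let $K$ be given by Lemma 2.2 for $\Delta=\alpha(\Delta_0+1)$, and let $K_1\ge4\alpha^2K$ be a power of two. Choose $\eta$ sufficiently small in terms of these constants, and put
$$\beta=\eta^{3/2},\qquad\tau=\eta^3.$$
A pair is *huge* if $p_{ij}>1-\eta$. For a solution $x$ of [LP], let $o_i$ be the huge mass on machine $i$.

We fix $x$, and later an auxiliary vector $f$. We will either find a schedule, or find an inequality that $(x,f)$ violates and $\sigma^*$ satisfies.

**Slots.** A machine is *rich* if its heavy mass is at least $\eta$, and *poor* otherwise. A rich machine gets one *heavy slot* for all its heavy mass. The heavy pairs on poor machines are the *exits*.

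On each machine, pour the light mass into *light slots* in order of non-increasing size. Fill each slot to 1 on a rich machine and to $1-o_i$ on a poor one. The *size* of a slot is that of its largest job, which is at most the size of any job in the previous slot. So the total size $\Lambda_i$ of the light slots satisfies

$$\Lambda_i\le1-\eta/3+\tau\ \text{ (rich)},\qquad \Lambda_i\le\frac{1-(1-\eta)o_i}{1-o_i}+\tau\le1+2\eta^2+\tau\ \text{ (poor)}.$$

Apply Lemma 2.1 to obtain a matching $M$ and demands $\mathcal Q$. A poor machine is *hard* if the jobs that $M$ puts on it have total size more than $1/2$.

**Room.** Consider nonnegative vectors $f=(f_{jr})$, indexed by pairs, that satisfy the following constraints.

- $f_{jr}\le x_{rj}$. On heavy pairs, $f_{jr}=0$ unless $M$ occupies a heavy slot of $r$.
- If $M$ puts $j$ on a hard machine $i$, then $\sum_rf_{jr}\le o_i$.
- If $M$ puts $j$ in the heavy slot of $i$, then $\sum_r f_{jr}=\sum_{j'\text{ heavy on }i}f_{j'i}$.
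- For all other jobs, $\sum_r f_{jr}=0$.

Write $d_r=\sum_{j\text{ light on }r}p_{rj}f_{jr}$.

The optimum gives such a vector. Let $i$ be a hard machine with a huge job in $\sigma^*$, and let $j$ be a job that $M$ puts on $i$. The *route* of $j$ moves it to $\sigma^*(j)$. If $j$ is heavy there and $M$ has a job in that machine's heavy slot, the route moves that job in the same way, and so on. Routes are finite and disjoint, because $\sigma^*$ has at most one heavy job per machine. Let $f^*$ be the sum of the routes that end in a light pair. Then $(x^*,f^*)$ satisfies all the constraints above.

Now fix $f$ satisfying them for $x$. For each pair $(j,r)$, move mass $f_{jr}$ of $j$ from machine $r$ to the slot $M(j)$. Heavy slots keep their total mass. A light slot of a hard machine $i$ gains at most $o_i$, which it had to spare. The free mass in the light slots of $r$, weighted by slot size, is now at least $d_r$.

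Cut this free mass, in slot order, into unit *dummy jobs*, and discard the remainder. Any placement of the dummies in their own slots occupies total size at least $d_r-\tau$. Apply Lemma 2.1 again, including the dummies, to obtain demands $\mathcal Q'$. Every assignment $z'$ provided by this second application has light load at most $\Lambda_r-\max(0,d_r-\tau)$ on $r$.

**The system.** The sources are the demands in $\mathcal Q$ and $\mathcal Q'$. Each hard machine $i$ has two *machine nodes*, $\mathrm{in}(i)$ and $\mathrm{leaf}(i)$. All values below are rounded down to powers of two.

*The main network* has a vertex for each job and a free sink for each machine. Each hard machine $r$ also has a *gate*, with arcs to its two nodes. A heavy pair $(j,r)$ *leads to*

- the job that $M$ puts in the heavy slot of $r$, if there is one;
- the gate of $r$, if $r$ is hard and the pair is huge;
- the free sink of $r$ otherwise.

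Each heavy pair $(j,r)$ gives an arc from $j$ to where it leads. For each job $j$ that $M$ puts on $i$, the node $\mathrm{in}(i)$ owns a request of value $p_{ij}/\beta$ with an arc to $j$. For each of its exits, a source owns a request of value $1/K_1$ with an arc to where the exit leads.

*The colored networks.* Number the machines by vectors over $\mathbb F_2$. Let $\mathcal X$ be the set of affine functions to $\mathbb F_2$, so $|\mathcal X|=O(n)$. For $i\ne r$, a quarter of the $\chi\in\mathcal X$ have $\chi(i)=0$ and $\chi(r)=1$.

For each $\chi$, take a new copy of the job vertices and the arcs between them. If $\chi(i)=0$ and $M$ puts $j$ on $i$, then $\mathrm{leaf}(i)$ owns a request of value $p_{ij}/(\beta|\mathcal X|)$ with an arc to this copy of $j$.

*Pools.* Put $N=\lceil\alpha|\mathcal X|n/\tau\rceil$. Each machine $r$ has a *small pool* and a *main pool*. A pool $\pi$ consists of $c_\pi N$ free sinks, where

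$$c_\pi=C\beta K_1\eta\ \text{ (small)},\qquad c_\pi=C\beta(1+K_1d_r)\ \text{ (main)},$$

rounded up to a multiple of $1/N$. Rounding changes $c_\pi$ by a factor less than 2.

For each light pair $(j,r)$ and each $\chi$, the copy of $j$ in network $\chi$ has an arc to a new *pool node* for the small pool of $r$. If $\chi(r)=1$, it also has an arc to a new pool node for the main pool of $r$. Each such node owns $k$ requests of value $1/k$, with arcs to all sinks of its pool. Here $k$ is $p_{rj}N/|\mathcal X|$ rounded up to a power of two, so $\alpha\le k\le c_\pi N/2$.

**The oracle.** A *class* is a pair $(\theta,d)$ of a weight and a depth. Each class holds a set of requests served by a set of nodes. Initially all classes are empty. Put $\theta_0=10^{-6}/(K_1n^2)$.

**Algorithm 2: Build$(v,\theta,d)$**

1. If $v$ is a machine node and $\theta<\theta_0$, fail.
2. Until the added requests of $v$ have value at least 1, look for an unused request $a$ of $v$, to be put in class $c=(\theta u(a),d+1)$:
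   - if the requests of $c$ together with $a$ are served by the nodes of $c$, add $a$;
   - if they would be served after adding one node $y$, and $(a,y)$ has not been tried in this call, run Build$(y,\theta u(a),d+1)$, and on success add $a$ and $y$.
3. If no option remains before value 1 is reached, undo all changes made by this call and fail.

Given $Z$, the oracle runs step 2 for each source copy at depth 0, without undoing anything. It returns the successful sources and the nodes that were built. This is a layered solution.

A call of weight $\theta$ adds requests of total weight at most $2^k\theta$ at $k$ levels below it. This is because each copy takes value less than 2, and each request adds at most one node.

### 4.1 Analysis

#### 4.1.1 The oracle succeeds or finds a violated inequality

We first describe $\sigma^*$ inside the system, by nodes $V^*$ and requests $A^*$. Let $i$ be a hard machine with a huge job in $\sigma^*$.

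If jobs of total size at least $1/4$ on $i$ have routes ending in heavy pairs, put $\mathrm{in}(i)$ in $V^*$ and their requests in $A^*$.

Otherwise put $\mathrm{leaf}(i)$ in $V^*$, and consider each route from $i$ that ends in a light pair on a machine $r$.

- If $r$ has a huge job in $\sigma^*$, use the small pool of $r$, for all $\chi$ with $\chi(i)=0$.
- If not, then $r\neq i$. Use the main pool of $r$, for all $\chi$ with $\chi(i)=0$ and $\chi(r)=1$.

Add the corresponding requests to $A^*$ and the pool nodes to $V^*$.

The routes show that $A^*$ is served by $V^*$. Every machine node in $V^*$ owns value at least $1/(32\beta)$ in $A^*$.

Define $L_\pi=2\eta$ for a small pool and $L_\pi=2d_r$ for the main pool of $r$. Let $L_\pi^*$ be this quantity evaluated at $f^*$. The nodes of $V^*$ in pool $\pi$ own at most $L^*_\pi N$ requests, and

$$\frac{L_\pi^*}{c_\pi}\le\frac2{C\beta},\qquad\frac{L_\pi}{c_\pi}\le\frac2{C\beta K_1}.\tag{1}$$

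**A potential.** Put $\gamma=256\beta$ and fix an order on $A^*$. Give each member of $V^*$ and $A^*$ a copy in every class. For the current contents of the classes, define $\varphi\in[0,1]$ by induction on the weight.

- For a pool node, $\varphi$ is the used fraction of its pool in the class where its requests go.
- For a machine node $v$ of weight below $\theta_0$, $\varphi(v)=1$. Otherwise $\varphi(v)=\min\{1,\gamma\sum_au(a)\varphi(a)\}$, summed over its requests in $A^*$.
- For a request $a$ in class $c$, $\varphi(a)$ is the measure of the $t\in[0,1]$ for which $a$ is spanned by the following: the requests present in $c$, the earlier members of $A^*$, and the nodes $y$ with $y\notin V^*$ or with $\varphi(y)>t$ in $c$.

Adding requests can only increase $\varphi$. For fixed $t$, the number of spanned members of $A^*$ is the nullity of $A^*$ in a contraction. It grows by at most one per newly contracted element.

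Integrating over $t$ gives the following bound in each class. The total increase of $\varphi$ on $A^*$ is at most the number of new non-pool requests plus the total increase on $V^*$.

For pool nodes, new requests of weight $m$ in pool $\pi$ raise $\sum w(y)\varphi(y)$ by at most $mL_\pi^*/c_\pi$.

Now suppose that, at depth $d+k$, we add non-pool requests of weight $n_k$ and requests of weight $m_{k,\pi}$ in pool $\pi$. Iterating the two bounds shows that $\sum w(v)\varphi(v)$, summed over machine nodes at depth $d$, grows by at most

$$\sum_{k\ge1}\gamma^kn_k+\sum_{k\ge2}\gamma^{k-1}\sum_\pi\frac{L^*_\pi}{c_\pi}m_{k,\pi}.\tag{2}$$

When all classes are empty, let $\Phi(\theta)$ be the sum of $\varphi$ over machine nodes of weight $\theta$. For $\theta\ge\theta_0$, the nullity bound gives $\Phi(\theta)\le\gamma\sum_uu\,\Phi(\theta u)$, summed over powers of two $u\le1/\alpha$. By induction $\Phi(\theta)\le n\sqrt{\theta_0/\theta}$. Hence

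$$\Phi(\theta)\le1/1000\quad\text{for }\theta\ge1/K_1.\tag{3}$$

**Lemma 4.1.** *If a copy $v$ of a node in $V^*$ has $\varphi(v)<1/2$, then Build succeeds on it.*

**Proof.** A pool node succeeds because half of its pool is unused. For a machine node we use induction on the weight.

During the call, (1) and (2) show that $\varphi(v)$ grows by at most $4\gamma+16\gamma/(C\beta)\le1/4$. So it stays below 1. The requests of $v$ in $A^*$ with $\varphi\ge1/4$ therefore have value less than $4/\gamma=1/(64\beta)$. Hence at every iteration, one of its requests $a\in A^*$ has $\varphi(a)<1/4$.

Call a node of $a$'s class *good* if it lies in $V^*$ and has $\varphi\le1/4$. Taking $t=1/4$, we see that $a$ is not spanned by the present requests and the nodes that are not good. In particular $a$ is unused.

Either $a$ can be added directly, or its fundamental circuit contains a good node $y$ that is not yet in the class. In the second case, adding $y$ serves $a$. By induction, Build succeeds on $y$. It also did not fail on $y$ earlier in this call, since $\varphi$ is monotone. So the loop never runs out of options. ∎

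**Lemma 4.2.** *Either the successful sources have at least half of the weight of $Z$, or we obtain a linear inequality that $(x^*,f^*)$ satisfies and $(x,f)$ violates.*

**Proof.** Let $Z_\theta$ be the sources of weight $\theta$ in $Z$. Let $F_\theta$ be the hard machines on whose two nodes Build failed in class $(\theta/K_1,1)$. Let $m_\pi$ be the weight of the requests of pool $\pi$ at depth 3. The inequality is

$$\sum_\theta\theta\sum_{i\in F_\theta}o_i\ \le\ \frac{w(Z)}{200}+2K_1\gamma\sum_\pi\frac{m_\pi}{c_\pi}L_\pi.\tag{4}$$

Here $F_\theta$, $m_\pi$ and $c_\pi$ are fixed, while $o_i$ and $L_\pi$ are affine functions of the variables.

*The optimum satisfies (4).* Suppose $i\in F_\theta$ has a huge job in $\sigma^*$. By Lemma 4.1, its node in $V^*$ ends with $\varphi\ge1/2$ in class $(\theta/K_1,1)$. The nodes built at depth 1 weigh at most $w(Z)$, so the requests $k$ levels below them weigh at most $2^kw(Z)$. By (1), (2) and (3),

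$$\frac1{2K_1}\sum_\theta\theta\sum_{i\in F_\theta}o_i^*\le\frac{w(Z)}{1000K_1}+\left(4\gamma+\frac{32\gamma^2}{C\beta}\right)w(Z)+\gamma\sum_\pi\frac{m_\pi}{c_\pi}L^*_\pi .$$

As $\beta$ is small compared with $1/K_1$, this implies (4).

*The current point violates (4) if more than half of the weight fails.* Each exit of a failed source of weight $\theta$ is either a huge pair on a machine of $F_\theta$, or leads to a gate or free sink already used in its class. At most $K_1|Z_\theta|$ of these are used, and each poor machine has exit mass below $\eta$.

Every source has exit mass at least $1/8$, and every exit lies in at most two sources. So the left side of (4) is at least $w(Z)/32-\eta K_1w(Z)\ge w(Z)/64$.

By (1) and $\sum_\pi m_\pi\le4w(Z)$, the right side is at most $(1/200+4096/C)\,w(Z)<w(Z)/64$. ∎

#### 4.1.2 From the trees to a schedule

**Lemma 4.3.** *If every oracle call made by Theorem 3.3 succeeds, we can find a schedule of makespan at most $2-3\epsilon$, for an absolute constant $\epsilon>0$.*

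**Proof.** Take $X$ and $O$ from Theorem 3.3, and fix a path for each request. Every vertex lies on at most $\alpha$ paths. Put $a=\beta/\alpha$.

The *size* of a request of $\mathrm{in}(i)$ for job $j$ is $p_{ij}$, and that of a request of $\mathrm{leaf}(i)$ is $p_{ij}/|\mathcal X|$. Every machine node in $O$ has requests of total size at least $a$. Every source has at least $K_1/\alpha$ requests.

A path ending in a pool node for $(j,r)$ has *load* $p_{rj}/|\mathcal X|\le k/N$. Each pool node in $O$ has at least $k/\alpha$ requests in $X$ and ends at most $\alpha$ paths. Each pool $\pi$ receives at most $\alpha c_\pi N$ requests. So the total load of $\pi$ is at most $\alpha^3c_\pi$.

Call $r$ *dense* if $K_1d_r\ge1$. The pool loads are at most

- $a/8$ in a small pool;
- $\Delta_0a$ in the main pool of a non-dense machine;
- $4\alpha^3C\beta K_1d_r$ in the main pool of a dense machine.

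*Separating senders from receivers.* Consider machines $i$ and $r$ whose leaves are in $O$, with $r$ not dense. Look at the paths from $\mathrm{leaf}(i)$ to the main pool of $r$. Let $b(i,r)$ be their share of the total size of $\mathrm{leaf}(i)$, and let $a\cdot\ell(i,r)$ be their load.

Put $W(i,r)=\min\{b(i,r),\ell(i,r)\}$, and $W(i,r)=0$ for dense $r$. Then $\sum_rW(i,r)\le1$ and $\sum_iW(i,r)\le\Delta_0$. The colorings ensure $W(i,i)=0$.

Form a graph on the requests whose paths end at leaves. Join requests ending at $\mathrm{leaf}(i)$ and $\mathrm{leaf}(r)$ with weight $W(i,r)+W(r,i)$. The weighted degree is at most $\alpha(\Delta_0+1)$.

Each owner sorts its requests in this graph by non-increasing size (sources use any order) and cuts them into groups of $K$, discarding the rest. Keep one request per group by Lemma 2.2. Also keep all requests of sources and in-nodes that do not end at leaves. Every in-node in $O$ keeps size at least $a/K-\tau\ge a/(2K)$, and every source keeps at least $\alpha$ requests.

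Call a leaf *selected* if a kept request ends there. A selected $\mathrm{leaf}(i)$ drops its paths to the main pool of each non-dense $r$ for which $\mathrm{leaf}(r)$ is selected and $b(i,r)\le\ell(i,r)$. It keeps size at least $7a/8$. The main pool of a non-dense machine with a selected leaf now receives load at most $a/8$ from selected leaves.

*The fractional assignment.* Give each source the uniform distribution on its kept requests. Let $z$ and $z'$ be the assignments from the two applications of Lemma 2.1. Start from $(z+z')/2$, with the dummies removed. Put
$$\mu=\frac1{8\alpha},\qquad\mu_0=\frac{\mu}{8K\Delta_0}.$$

Push mass $\mu$ along each kept path of an in-node, and mass $\mu_0/|\mathcal X|$ along each kept path of a selected leaf. Pushing moves each job on the path from its slot in $M$ to the machine given by its outgoing arc. A job moves mass at most $\alpha(\mu+\mu_0)\le1/4$, and it has at least that much in its slot.

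The heavy mass on every machine is at most 1:

- A heavy slot occupied in $M$ keeps its mass.
- Any other heavy slot has mass at most $1/2+\alpha\mu$.
- A poor machine gets at most $1/2$ from sources, since at most $2\alpha$ requests bring at most $1/(4\alpha)$ each. It gets at most $2\alpha\mu=1/4$ from pushes.

On a dense machine, $z'$ saves light load at least $(d_r-\tau)/2\ge d_r/4$, which exceeds what its main pool adds. Apart from this, pools add at most $2\mu_0\Delta_0a$ to any machine. There are four cases.

1. A rich machine has light load at most $1-\eta/3+\tau+2\mu_0\Delta_0a$.
2. On a poor machine that is not hard, the slots occupied in $M$ have total size at most $1/2+\tau$, and $z$ uses only these. Its light load is below $0.8$.
3. A hard machine without huge mass has light load at most $1+2\eta^2+\tau+2\mu_0\Delta_0a$. Its heavy jobs have size at most $1-\eta$.
4. A hard machine with huge mass has its in-node in $O$ or its leaf selected. An in-node evicts at least $\mu a/(2K)=4\mu_0\Delta_0a$. A selected leaf evicts at least $7\mu_0a/8$, and its machine receives at most $\mu_0a/4$ beyond any saved room. Either way the light load is at most $1+2\eta^2+\tau-\mu_0a/2$.

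Rounding, and the jobs set aside in Section 2, add at most $2\tau$ to each light load. Now $a$ is a constant times $\eta^{3/2}$, so it is much larger than $\eta^2$ and much smaller than $\eta$. In all four cases the final load is at most $2-\mu_0a/4$. Take $\epsilon=\mu_0a/12$. ∎

#### 4.1.3 Termination and running time

We use the ellipsoid method in the following standard form [GLS88]. Suppose each queried point is either accepted or separated by an inequality of polynomially bounded encoding length. Then after polynomially many queries, some point has been accepted or the inequalities found are infeasible.

**Proof of Theorem 1.1.** Run the ellipsoid method on $x$, starting from [LP]. For each feasible $x$, compute the slots and $M$, and run a second ellipsoid method on $f$. For each feasible $f$, build the system and run Theorem 3.3. By Lemmas 4.2 and 4.3, we obtain either a schedule or a violated inequality (4).

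Suppose the inner method ends without a schedule. We then have polynomially many inequalities in $(x,f)$ that $(x^*,f^*)$ satisfies, and that have no solution $f$ for the current $x$. By Farkas' lemma, a nonnegative combination of them eliminates $f$ and is violated by $x$. It is satisfied by $x^*$, and an extreme such combination has polynomially bounded encoding length. We return it to the outer method.

Since $x^*$ satisfies every inequality of the outer method, that method must end with a schedule.

All steps take expected polynomial time except Build. Its weights decrease by a factor of at least $\alpha$ per level, from $n^{O(1)}$ to $\theta_0$. Its recursion therefore has depth $O(\log n)$ and polynomial branching, and takes time $n^{O(\log n)}$. ∎

**Proof of Theorem 1.2.** Only Build needs a better bound. Calls on leaves and pool nodes take polynomial time.

If each job has at most two machines, each job matched by $M$ has at most one outgoing arc in the main network, apart from a loop. So a request of an in-node can reach at most one gate, and causes at most two recursive calls.

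The requests of an in-node have total value at most $2/\beta$. So the calls on machine nodes $k$ levels below a call of weight $\theta$ have total weight at most $(4/\beta)^k\theta$. This is polynomial, because $k=O(\log n)$. Each call that does not fail at once has weight at least $\theta_0$, so the number of calls is polynomial. ∎

## 5 Conclusions

For heavy and light processing times, the factor 2 can be beaten by a constant even when the sizes are unrelated across machines.

The main question left is whether medium processing times can be included. Our proof uses their absence twice. First, each machine has at most one non-light job in the optimum, so routes never merge. Second, a machine can shed a small fraction of its load by evicting many tiny jobs. With medium jobs, several routes can displace the same job, and a machine may have only two or three jobs to choose from. Theorem 3.3 does not cover such nodes of small degree.

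The case of two machines per job seems the natural place to start, since a positive answer there could give a polynomial time algorithm for unrelated graph balancing.
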